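\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\oN}{\overline{N}}
\newcommand{\oU}{\overline{U}}

\title[Irreducibility of $p$-adic Banach principal series]{A short proof of the irreducibility criterion for $p$-adic Banach principal series}
\author{Claude}
\date{Autonomous unpublished manuscript}

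\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a finite extension of $\Q_p$.
Abe and Herzig determined when the continuous parabolic induction of a finite-dimensional unitary $p$-adic representation is topologically irreducible.
We give a short proof of their theorem, based on the Bruhat decomposition and on the fact that maps of admissible Banach representations have closed image.
The proof needs no restriction on $p$, and it gives a necessary and sufficient condition for non-unitary inducing representations as well.
In particular it proves Schneider's irreducibility conjecture, in the corrected form given by Abe and Herzig.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ and $C$ be finite extensions of $\Q_p$, and let $G$ be the group of $F$-points of a connected reductive $F$-group.
Choose a minimal parabolic subgroup $B = ZU$ and a standard parabolic subgroup $P = LN$.
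A continuous representation $\sigma$ of $L$ on a finite-dimensional $C$-vector space gives rise to the \emph{Banach principal series}
\[
(\Ind_P^G\sigma)^\cts = \{f\colon G\to\sigma \text{ continuous} : f(\ell ng) = \sigma(\ell)f(g) \text{ for } \ell\in L,\ n\in N,\ g\in G\},
\]
on which $G$ acts by right translation.
We ask when it is (topologically) irreducible.
For unitary $\sigma$ the answer is the main theorem of Abe--Herzig \cite{AH}.
The purpose of this paper is to prove that theorem by a direct argument with functions on $P\backslash G$.
The same argument answers the question for every $\sigma$.

\subsection{Unitary case}

Write $\Delta$ and $\Delta_L$ for the simple relative roots of $G$ and $L$.
For $\alpha\in\Delta$ let $L_\alpha$ be the standard Levi subgroup with simple root $\alpha$, and let $L'_\alpha$ be the normal closure of $U\cap L_\alpha$ in $L_\alpha$.

\begin{thm}[Theorem~\ref{thm:unitary}]\label{thm:unitary-intro}
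If $\sigma$ is absolutely irreducible and unitary, then the following are equivalent:
\begin{enumerate}
\item $(\Ind_P^G\sigma)^\cts$ is reducible;
\item $\sigma$ is trivial on $Z\cap L'_\alpha$ for some $\alpha\in\Delta\setminus\Delta_L$;
\item $\sigma$ extends continuously to a standard Levi subgroup larger than $L$.
\end{enumerate}
More generally, this holds whenever the central character of $\sigma$ is dominant.
\end{thm}

The unitary statement is \cite[Theorem 1.1]{AH}.
There it is assumed that $C$ is sufficiently large, that $p>2$ in types $B$, $C$, $F_4$, and that $p>3$ in type $G_2$.
None of this is needed here.
Dominance is recalled in \S\ref{sec:unitary}.
In \S\S\ref{sec:unitary}--\ref{sec:O} we recover all three parts of the more precise version \cite[Theorem 3.33]{AH}.

\subsection{Schneider's conjecture}

Suppose that $G$ is split and that $C$ contains a Galois closure of $F$.
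Following \cite{AH}, call a character of $F^\times$ \emph{non-positive algebraic} if it is a product of non-positive integer powers of the embeddings $F\to C$.

\begin{thm}[Theorem~\ref{thm:split}]\label{thm:split-intro}
For a continuous character $\chi\colon Z\to C^\times$, the representation $(\Ind_B^G\chi)^\cts$ is reducible if and only if $\chi\circ\alpha^\vee$ is non-positive algebraic for some simple root $\alpha$.
\end{thm}

This implies \cite[Conjecture 2.5]{Sch} for $F=\Q_p$, and for general $F$ it implies the corrected form of that conjecture in \cite[\S1.2]{AH}.
It also contains \cite[Theorems 1.2 and 1.3]{AH}.

\subsection{A criterion}

Both theorems are deduced from one statement.
For a parabolic subgroup $Q\supset P$ let $L_Q$ be its Levi subgroup containing $L$.

\begin{thm}[Theorem~\ref{thm:criterion}]\label{thm:criterion-intro}
Let $\sigma$ be any irreducible finite-dimensional continuous representation of $L$.
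Then $(\Ind_P^G\sigma)^\cts$ is reducible if and only if $(\Ind_{P\cap L_Q}^{L_Q}\sigma)^\cts$ has a nonzero finite-dimensional subrepresentation for some parabolic subgroup $Q\supsetneq P$.
\end{thm}

One may take $Q$ minimal among the parabolic subgroups strictly containing $P$.
For $P=B$ reducibility is therefore detected by the groups $L_\alpha$ with $\alpha$ simple, which answers a question raised in \cite[\S1.2]{AH}.

\subsection{Sketch of proof of Theorem~\ref{thm:criterion-intro}}

Let $\pi$ be a nonzero closed subrepresentation.
We enlarge a closed union $Y$ of Bruhat cells, one cell at a time, until no nonzero element of $\pi$ vanishes \emph{near} $Y$.
By admissibility, a sequence in $\pi$ then converges as soon as it converges uniformly near $Y$.

On the other hand, some $f\in\pi$ vanishes near all cells of $Y$ except the last.
We apply powers of a torus element to $f$.
This shrinks its support along the last cell and makes it almost constant in the transverse directions.
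The resulting functions may be very large far from $Y$, but by the previous paragraph this does not matter.
That is why unitarity plays no role.
Taking integer combinations of translates and passing to the limit, we find a completely explicit vector $\varphi\in\pi$.
On an open chart it is a characteristic function along the cell and is constant in the transverse directions.

If the last cell is open, then $\varphi$ generates the whole principal series.
If not, we use that $\varphi$ is locally analytic, which again need only be checked near $Y$.
This forces the transverse directions to come from a parabolic subgroup $Q\supsetneq P$, and $\varphi|_{L_Q}$ generates a finite-dimensional representation.
Theorem~\ref{thm:unitary-intro} follows by taking a determinant.

\subsection{Previous work}

The only earlier proof of Theorem~\ref{thm:unitary-intro} that we know is the one in \cite{AH}.
It extends the theory of Orlik--Strauch \cite{OS} to non-split groups and computes locally analytic socles, in order to reduce to smooth inductions.
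It then locates the reducibility points of these by means of results of Harish-Chandra, Silberger, Shahidi and Waldspurger, the classification of groups of rank one, and the global Jacquet--Langlands correspondence.
We use none of this, nor the density of locally analytic vectors.
(The results of \cite{AH} on Harish-Chandra's $\mu$-function are bypassed, not reproved.)
Our one substantial input is the basic theorem on admissible representations of Schneider--Teitelbaum \cite{ST}, which is also used throughout \cite{AH}.
For the easy implications of Theorem~\ref{thm:unitary-intro} we argue as in \cite{AH}, using a group-theoretic fact from \cite{AHHV}.

The use of admissibility to study principal series goes back to the case of $\GL_2(\Z_p)$ in \cite{ST}.
Theorem~\ref{thm:split-intro} was known for $\GL_2(\Q_p)$ \cite{Sch}, for characters with strictly dominant absolute value \cite{BH}, in semisimple rank one and under dominance or genericity conditions \cite{AH}, and for $\GL_3(F)$ \cite{AH3}.
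The idea of Lemma~\ref{lem:approx}, which combines a contracting element with fixed vectors of a pro-$p$ group, is not new.
It underlies the density lemmas \cite[Lemma 2.2]{AH} and \cite[Lemma 2.2]{AH3}, and it is familiar from the mod $p$ theory; see \cite{Vig} for the graded pieces of the Bruhat filtration and \cite{AHV} for general coefficients.
What we add is its use in a neighborhood of a cell that need not be open, with admissibility controlling the rest of the flag variety, and the analysis of the resulting vector.

\subsection{Notation}\label{sec:notation}

Representations have coefficients in $C$, and $V'$ is the dual of $V$.
We denote algebraic groups and their groups of rational points by the same letter, and Lie algebras by gothic letters.
Let $S$ be the maximal split torus with centralizer $Z$, and $A_L\subset S$ the maximal split central torus of $L$.
A bar denotes the opposite unipotent radical.
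We put
\[
I_Q := (\Ind_{P\cap L_Q}^{L_Q}\sigma)^\cts,\qquad I := I_G = (\Ind_P^G\sigma)^\cts .
\]
These are Banach spaces for the topology of uniform convergence on compact sets.
We say that $z\in S$ \emph{contracts} a unipotent subgroup $H$ if it normalizes $H$ and $z^nhz^{-n}\to1$ as $n\to\infty$, uniformly for $h$ in compact subsets of $H$.

We use standard structure theory freely \cite[\S14, \S21]{Bo}.
In particular, $P\backslash G$ is compact and $\oN\to P\backslash G$ is an open embedding with dense image.
A unipotent group is an increasing union of compact open subgroups, all of which are pro-$p$.
If $ZU_w$ is any minimal parabolic subgroup with Levi subgroup $Z$, and
\begin{equation}\label{eq:DH}
H := \oN\cap U_w,\qquad D := \oN\cap\oU_w,
\end{equation}
then $PU_w=PH$, and the product maps $D\times H\to\oN$ and $H\times D\to\oN$ are isomorphisms of varieties.

\section{Irreducibility criterion}

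In this section we assume that $F=\Q_p$, as we may by restriction of scalars.
The finite-dimensional continuous representation $\sigma$ is then locally analytic \cite[Part II, \S V.9]{Se}.
We fix a nonzero closed subrepresentation $\pi\subset I$.

\subsection{Banach representations}

A Banach representation of a compact $p$-adic Lie group $K$ is \emph{admissible} if it is isomorphic to a closed subrepresentation of $C^0(K,C)^r$ for some $r$.
Equivalently, its dual is finitely generated over the Iwasawa algebra of $K$.
As this algebra is noetherian, one has the following.

\begin{thm}[{\cite[\S3]{ST}}]\label{thm:ST}
A continuous equivariant linear map between admissible Banach representations of $K$ has closed image.
\end{thm}

Recall that a vector is \emph{locally analytic} if its orbit map is locally analytic.

\begin{lem}\label{lem:restriction}
Let $\Omega=P\Omega$ be an open and closed subset of $G$ on which no nonzero element of $\pi$ vanishes identically.
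\begin{enumerate}
\item A sequence in $\pi$ that converges uniformly on compact subsets of $\Omega$ converges in $\pi$.
\item If $f\in\pi$ and $f|_\Omega$ is a locally analytic function, then $f$ is a locally analytic vector of $\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
By compactness of $P\backslash G$ we can write $\Omega=\bigcup_{i=1}^rPg_iK$ with $K$ a compact open subgroup.
The $K$-equivariant map
\[
j\colon\pi\to C^0(K,\sigma)^r,\qquad f\mapsto(k\mapsto f(g_ik))_i,
\]
is injective.
The same formula, with representatives for all of $P\backslash G/K$, shows that $\pi$ is admissible.
By Theorem~\ref{thm:ST} and the open mapping theorem, $j$ is an isomorphism onto a closed subspace.
This gives (i).
In (ii), the orbit map of $j(f)$ is given near $1$ by a convergent power series.
Its values lie in the closed subspace $j(\pi)$, hence so do its coefficients.
\end{proof}

\subsection{An approximation lemma}

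\begin{lem}\label{lem:approx}
Suppose that $z$ contracts the unipotent subgroup $H$, and let $H_0\subset H$ be a compact open subgroup.
Let $\theta$ be a continuous compactly supported function from $H$ to a finite-dimensional normed space $E$, and put $\theta_n(u):=\theta(z^{-n}uz^n)$.
Then for any $m\ge1$ the function $1_{H_0}\cdot\theta(1)$ is a uniform limit of $\Z$-linear combinations of the functions
\[
u\mapsto\theta_n(uh)\qquad(h\in H_0,\ n\in m\Z_{>0}).
\]
\end{lem}

\begin{proof}
Replacing $m$ by a multiple, we may assume that $H_0$ contains both $z^mH_0z^{-m}$ and the support of $\theta_m$.
Let $A$ be the quotient of $E$ by an arbitrarily small ball around $0$.
It is a discrete $p$-power torsion group.
Let $M\subset C^\infty(H_0,A)$ be the subgroup generated by the images of the given functions.
It is stable under right translation by $H_0$ and under $\eta\mapsto\eta(z^{-m}\cdot z^m)$, where functions are extended by zero.
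We must show that the image of $\theta(1)$ lies in
\[
A_0:=\{a\in A: 1_{H_0}\cdot a\in M\}.
\]

The subgroups $z^{km}H_0z^{-km}$ form a neighborhood basis of $1$, so $M\supset C^\infty(H_0,A_0)$.
If $M/C^\infty(H_0,A_0)\subset C^\infty(H_0,A/A_0)$ were nonzero, it would contain a nonzero element fixed by the pro-$p$ group $H_0$, that is, a nonzero constant function.
This contradicts the definition of $A_0$.
So all elements of $M$ take values in $A_0$, and we conclude since $\theta(1)=\theta_m(1)$.
\end{proof}

\subsection{An explicit vector}

The following proposition is the main step.

\begin{prop}\label{prop:vector}
There exist a decomposition $\oN=DH$ as in \eqref{eq:DH} and a nonzero $v\in\sigma$ with the following property.
For every sufficiently small compact open subgroup $H_0\subset H$ there is a locally analytic vector $\varphi\in\pi$ such that
\begin{equation}\label{eq:phi}
\varphi(du)=1_{H_0}(u)\,v\qquad\text{for all }d\in D,\ u\in H.
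\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the cell.}
Choose closed subsets $\varnothing=Y_0\subset Y_1\subset\dots\subset Y_r=G$ such that each $Y_i\setminus Y_{i-1}$ is a single $(P,B)$-double coset.
Let $i\ge1$ be the least index such that no nonzero element of $\pi$ vanishes on a neighborhood of $Y_i$.
Write $Y_i\setminus Y_{i-1}=PwB$ with $w$ normalizing $S$, and put
\[
B_w=ZU_w:=wBw^{-1},\qquad Y:=Y_iw^{-1},\qquad Y_-:=Y_{i-1}w^{-1}.
\]
Define $D$ and $H$ by \eqref{eq:DH}.
Then $Y=Y_-\sqcup PH$ and $Y_-B_w=Y_-$.
Since $\pi$ is stable under $w$, no nonzero element of $\pi$ vanishes near $Y$, whereas the $B_w$-stable subspace
\[
\pi_-:=\{f\in\pi: f\text{ vanishes on a neighborhood of }Y_-\}
\]
is nonzero.
Let $E:=\{f(1):f\in\pi_-\}$, a $Z$-stable subspace of $\sigma$.

By compactness, any $f\in\pi_-$ vanishes on $Y_-K$ for some compact open subgroup $K$.
For such $K$ and for $u\in H$, $k\in K$ we have $ukf\in\pi_-$, so
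\begin{equation}\label{eq:values}
f(HK)\subset E.
\end{equation}
If $f\neq0$, it cannot vanish on the neighborhood $YK=Y_-K\cup PHK$ of $Y$.
Hence $E\ne0$.

\smallskip
\emph{Step 2: normalizations.}
Choose $z\in S$ contracting $U_w$, so that $z^{-1}$ contracts $\oU_w$.
After replacing $z$ by a power, there is $c\in C^\times$ such that $T:=c^{-1}\sigma(z)|_E$ has spectral radius $1$.
Then $T$ preserves a lattice in $E$, and we give $E$ the associated norm.
Reducing modulo powers of $p$, we see that $T^{n!}$ converges to an idempotent $e$.
It is nonzero because the spectral radius is $1$.
(If $\sigma$ is a character, one simply takes $T=e=1$.)
Fix $f\in\pi_-$ with $v:=e(f(1))\neq0$.

There is a compact open subgroup $K$ such that
\begin{equation}\label{eq:vanish}
z^nf\text{ vanishes on }Y_-K\text{ for all }n\ge0.
\end{equation}
Indeed, suppose that $f$ vanishes on $Y_-K_1$, and let $\mathcal V$ be a neighborhood of $1$ in $\oU_w$ with $z^{-n}\mathcal Vz^n\subset K_1$ for all $n\ge0$.
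Then $z^nf$ vanishes on $Y_-\mathcal V=Y_-B_w\mathcal V$, and $B_w\mathcal V$ is a neighborhood of $1$ in $G$.

The set $H\setminus Y_-K$ is homeomorphic to the image of $Y\setminus Y_-K$ in $P\backslash G$, so it is compact.
Hence $\theta:=e\circ f|_H$ has compact support, and $\theta(1)=v$.
Choose a compact open subgroup $\oN_0\subset\oN$ containing $H\setminus Y_-K$ and $\oN\cap K$.
Then
\[
\Omega:=Y_-K\cup P\oN_0
\]
is an open and closed neighborhood of $Y$, so Lemma~\ref{lem:restriction} applies to it.

\smallskip
\emph{Step 3: the functions $z^nf$.}
For $y\in\oN$ write $y_n:=z^{-n}yz^n$.
Let $R\subset\oN$ be compact, and write $x\in R$ as $x=du=\tilde u\tilde d$ with $d,\tilde d\in D$ and $u,\tilde u\in H$.
Then $d_n\to1$ and $\tilde d_n\to1$ uniformly on $R$.
Take $n$ so large that both always lie in $\oN\cap K$.
Then $f(x_n)\in E$ by \eqref{eq:values}.

We claim that $f(x_n)-f(u_n)\to0$ uniformly on $R$.
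If $x_n\notin\oN_0$, then $u_n$ and $\tilde u_n$ lie outside $\oN_0$, hence in $Y_-K$.
So does $x_n=\tilde u_n\tilde d_n$, and thus $f(x_n)=f(u_n)=0$.
If $x_n\in\oN_0$, then also $u_n=d_n^{-1}x_n\in\oN_0$, and we use the uniform continuity of $f$ on $\oN_0$.
This proves the claim.

Now $c^{-n}(z^nf)(x)=T^nf(x_n)$, and $\lVert T^{km}-e\rVert\le\lVert T^m-e\rVert$ for all $k\geq1$.
Given $\varepsilon>0$, we can therefore find $m\ge1$ such that
\begin{equation}\label{eq:estimate}
\bigl\lvert c^{-n}(z^nf)(du)-\theta(z^{-n}uz^n)\bigr\rvert\le\varepsilon\qquad\text{for all }du\in R,\ n\in m\Z_{>0}.
\end{equation}

\smallskip
\emph{Step 4: passing to the limit.}
Let $H_0$ be any open subgroup of $H\cap K$, and take for $R$ a compact open subgroup of $\oN$ containing $H_0$.
The estimate \eqref{eq:estimate} is preserved by right translation by $H_0$.
By the ultrametric inequality it is also preserved by taking $\Z$-linear combinations.
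So Lemma~\ref{lem:approx} provides a $\Z$-linear combination of the vectors $c^{-n}hz^nf\in\pi$, with $h\in H_0$ and $n>0$, that is within $\varepsilon$ of $du\mapsto1_{H_0}(u)v$ on $R$.
It vanishes on $Y_-K$ by \eqref{eq:vanish}.

Let $R$ exhaust $\oN$ and let $\varepsilon\to0$.
We obtain a sequence in $\pi$ that vanishes on $Y_-K$ and converges uniformly on compact subsets of $P\oN$.
By Lemma~\ref{lem:restriction}(i) it has a limit $\varphi\in\pi$.
This limit satisfies \eqref{eq:phi} and vanishes on $Y_-K$.
In particular $\varphi|_\Omega$ is locally analytic, so $\varphi$ is a locally analytic vector by Lemma~\ref{lem:restriction}(ii).
\end{proof}

\subsection{Locally analytic vectors}

We use the analyticity of $\varphi$ twice.

\begin{lem}\label{lem:parabolic}
In Proposition~\ref{prop:vector} we have $D=\oN\cap L_Q$ for some parabolic subgroup $Q\supset P$.
\end{lem}

\begin{proof}
The function $\varphi(g)=(g\varphi)(1)$ is locally analytic on $G$.
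A nonzero convergent power series on a polydisc does not vanish on any nonempty open subset, so the (closed) support $\Sigma$ of $\varphi$ is open.
As $P\backslash\Sigma$ is compact, $\Sigma K=\Sigma$ for some compact open subgroup $K$.
By \eqref{eq:phi} we have $\Sigma\cap\oN=DH_0$.

Let $a\in A_L$ contract $N$.
Suppose that $b\in P$ and $d\in D$ are close to $1$.
Then $a^nba^{-n}\in K$ for all $n\ge0$, and $db\in P\tilde du$ for some $\tilde d\in D$ and $u\in H$.
Since $a^n(db)a^{-n}\in DK\subset\Sigma$, we get $a^nua^{-n}\in H_0$ for all $n\ge0$.
But $a^{-1}$ contracts $\oN$, so $u=1$.
Thus $b^{-1}db\in PD$.

Differentiating in $d$ and then in $b$ gives $[\mathfrak p,\mathfrak d]\subset\mathfrak p\oplus\mathfrak d$.
So $\mathfrak p\oplus\mathfrak d$ is a subalgebra containing $\mathfrak p$, and is therefore the Lie algebra of a parabolic subgroup $Q\supset P$.
The unipotent groups $\oN\cap L_Q=\oN\cap Q$ and $D$ have the same Lie algebra, so they are equal.
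\end{proof}

\begin{lem}\label{lem:finite}
A locally analytic vector of $I$ that is fixed by $\oN$ generates a finite-dimensional representation of $G$.
\end{lem}

\begin{proof}
The space $W$ of all such vectors is $L$-stable.
As $P\oN$ is dense, evaluation at $1$ is injective on $W$, so $\dim W<\infty$.
Let $a\in A_L$ contract $N$.
The subspace $\mathfrak n^kW\subset I$ is a quotient of $\mathfrak n^{\otimes k}\otimes W$, so the eigenvalues of $a$ on it tend to $0$ as $k\to\infty$.
Since $a^{-1}$ is a bounded operator on $I$, it follows that $\mathfrak n^kW=0$ for large $k$.

Hence $V:=\sum_{k\ge0}\mathfrak n^kW$ is finite-dimensional and $a$-stable.
By Taylor expansion $nW\subset V$ for $n\in N$ close to $1$.
Conjugating by powers of $a$ gives the same for all $n\in N$.
So $gW\subset V$ for all $g$ in the dense subset $NL\oN$, and hence for all $g\in G$.
\end{proof}

\subsection{A criterion}

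For a parabolic subgroup $Q\supset P$ consider the condition
\begin{equation}\tag{$*_Q$}
I_Q\text{ has a nonzero finite-dimensional $L_Q$-subrepresentation.}
\end{equation}
A nonzero subrepresentation contains a function that does not vanish at $1$.
So restriction of functions shows that $(*_Q)$ implies $(*_{Q_1})$ whenever $P\subset Q_1\subset Q$.
The condition is unaffected by a finite extension of $C$, since the extended representation is, over $C$, a finite sum of copies of $I_Q$.

\begin{thm}\label{thm:criterion}
Suppose that $\sigma$ is irreducible.
Then $I$ is reducible if and only if $(*_Q)$ holds for some $Q\supsetneq P$.
In that case it holds for some $Q$ with $\lvert\Delta_{L_Q}\setminus\Delta_L\rvert=1$.
\end{thm}

\begin{proof}
Let $V\subset I_Q$ be a nonzero finite-dimensional subrepresentation, where $Q\supsetneq P$.
Then $V$ is closed, and $V\neq I_Q$ because $I_Q$ is infinite-dimensional.
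As $G\to Q\backslash G$ has a continuous section, $(\Ind_Q^GV)^\cts$ is a nonzero proper closed subrepresentation of $(\Ind_Q^GI_Q)^\cts=I$.

Conversely, let $\pi\subset I$ be a nonzero closed subrepresentation.
Take $D$, $v$, $\varphi$ and $Q$ from Proposition~\ref{prop:vector} and Lemma~\ref{lem:parabolic}.
The restriction $\varphi|_{L_Q}$ is a locally analytic vector of $I_Q$ with constant value $v$ on $D=\oN\cap L_Q$.
It is fixed by $D$, because $(P\cap L_Q)D$ is dense in $L_Q$.
Lemma~\ref{lem:finite}, applied to $L_Q$, shows that $(*_Q)$ holds.

It remains to show that $Q=P$ implies $\pi=I$.
In this case $D=1$ and $H=\oN$, and $\varphi$ is supported on $PH_0$.
Regard compactly supported functions $\oN\to\sigma$ as elements of $I$.
Varying $H_0$ and translating by $\oN$, we get $C_c^\infty(\oN,C)\otimes v\subset\pi$.
The vectors $v$ with this property form an $L$-stable subspace, which must be all of $\sigma$.
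Since $\pi$ is closed, it contains every element of $I$ whose support lies in $P\oN$.
Finally, $P\backslash G$ is a finite disjoint union of compact open sets, each contained in a translate of $P\backslash P\oN$.
So $\pi=I$.

The last assertion follows from the remarks before the theorem.
\end{proof}

\section{Applications}

The field $F$ is again arbitrary.

\subsection{Unitary case}\label{sec:unitary}

We first record a standard fact from highest weight theory.

\begin{lem}\label{lem:weight}
Let $V\neq0$ be a finite-dimensional continuous representation of $G$.
Then $V^U\ne0$.
If $V$ is irreducible, then $V^U$ and $V_U$ are irreducible representations of $Z$.
\end{lem}

\begin{proof}
Every $u\in U$ has conjugates tending to $1$, so it acts unipotently.
Hence $V^U\ne0$ by Kolchin's theorem.
Let $V$ be irreducible and let $W\subset V^U$ be nonzero and $Z$-stable.
As $\oU B$ is dense in $G$, the space $V$ is spanned by $\oU W$, so $W$ surjects onto $V_{\oU}$.
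Since $\oU$ is conjugate to $U$, we get $\dim V^U\ge\dim W\ge\dim V_U$.
The same inequality for $V'$ reads $\dim V_U\ge\dim V^U$.
So $W=V^U$, and $V^U$ is irreducible.
So is $V_U$, being dual to $(V')^U$.
\end{proof}

Let $\sigma$ be absolutely irreducible, with central character $\omega_\sigma$.
For $\alpha\in\Delta\setminus\Delta_L$ let $L(\alpha)$ be the standard Levi subgroup with simple roots $\Delta_L\cup\{\alpha\}$.
Let $\mu_\alpha$ be a cocharacter of $A_L$ that takes values in the derived group of $L(\alpha)$ and satisfies $\langle\alpha,\mu_\alpha\rangle>0$.
It is unique up to a positive rational factor.
We call $\omega_\sigma$ \emph{dominant} if
\[
\lvert\omega_\sigma(\mu_\alpha(p))\rvert\le1\qquad\text{for all }\alpha\in\Delta\setminus\Delta_L.
\]
In the notation of \cite[\S3.5]{AH}, this says that $e(\omega_\sigma|_{A_L})$ is dominant.
It holds if $\sigma$ is unitary.

By Lemma~\ref{lem:weight}, applied to $L$ over all finite extensions of $C$, the $Z$-representation $\sigma_{U\cap L}$ is absolutely irreducible.
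This is \cite[Theorem 3.33(i)]{AH}.
If its central character is dominant, then so is $\omega_\sigma$.
Indeed, the two characters agree on $A_L$, and $\mu_\alpha$, being dominant for $L(\alpha)$, is a non-negative rational combination of simple coroots.
So the following theorem contains both Theorem~\ref{thm:unitary-intro} and \cite[Theorem 3.33(iii)]{AH}.

\begin{thm}\label{thm:unitary}
Suppose that $\sigma$ is absolutely irreducible and that $\omega_\sigma$ is dominant.
Then the following are equivalent:
\begin{enumerate}
\item $I$ is reducible;
\item $\sigma$ is trivial on $Z\cap L'_\alpha$ for some $\alpha\in\Delta\setminus\Delta_L$;
\item $\sigma$ extends to a continuous representation of $L_Q$ for some $Q\supsetneq P$.
\end{enumerate}
\end{thm}

\begin{proof}
(i)$\Rightarrow$(iii).
By Theorem~\ref{thm:criterion} there is a nonzero finite-dimensional subrepresentation $V\subset I_Q$, where $L_Q=L(\alpha)$ for some $\alpha$.
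Put $a:=\mu_\alpha(p)$.
The product of the conjugates of $a$ under the Weyl group of $L_Q$ is $1$, so $\lvert\det(a|_V)\rvert=1$.
By dominance, $T:=\omega_\sigma(a)^{-1}a|_V$ satisfies $\lvert\det T\rvert\ge1$.
For $f\in V$ and $x\in\oN\cap L_Q$ we have
\[
(T^nf)(x)=f(a^{-n}xa^n)\longrightarrow f(1).
\]
The evaluations at these points $x$ span $V'$.
So $T^n$ converges to an endomorphism $T_\infty$ of $V$ that kills every $f$ with $f(1)=0$.
But $\lvert\det T_\infty\rvert\ge1$.
Hence the $L$-equivariant map $V\to\sigma$, $f\mapsto f(1)$, is injective.
It is then an isomorphism, and $V$ is the required extension.

(iii)$\Rightarrow$(i) and (ii).
In the extension, the $N\cap L_Q$-invariants are $L$-stable, and they are nonzero by Lemma~\ref{lem:weight}.
So $N\cap L_Q$ acts trivially.
Thus $v\mapsto(g\mapsto gv)$ embeds the extension into $I_Q$, and Theorem~\ref{thm:criterion} gives (i).
For $\alpha\in\Delta_{L_Q}\setminus\Delta_L$ the kernel of the extension contains $U\cap L_\alpha$, hence $L'_\alpha$.
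This gives (ii).

(ii)$\Rightarrow$(iii).
Let $\Gamma$ be the normal closure of $N\cap L(\alpha)$ in $L(\alpha)$.
By \cite[II.5 Corollary, II.6 Proposition]{AHHV} we have $L(\alpha)=L\Gamma$ and $\oN\cap L(\alpha)\subset\Gamma$, and $L\cap\Gamma$ is the normal closure of $Z\cap L'_\alpha$ in $L$.
So $\sigma$ extends to a representation of $L(\alpha)$ that is trivial on $\Gamma$.
The extension is continuous on the open set $(N\cap L(\alpha))L(\oN\cap L(\alpha))$, hence everywhere.
\end{proof}

\subsection{Reformulation in category \texorpdfstring{$\mathcal O$}{O}}\label{sec:O}

Part (ii) of \cite[Theorem 3.33]{AH} is stated in a different language, and we now translate $(*_Q)$ into it.
Regard $G$ as a group over $\Q_p$, and allow finite extensions of $C$.
The category $\mathcal O^Q$ consists of the finitely generated $U(\mathfrak g_C)$-modules that are sums of absolutely simple $\mathfrak l_{Q,C}$-modules and are equipped with a compatible locally finite, locally analytic action of $Q$.
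An irreducible finite-dimensional continuous representation $W$ of $L_Q$ is semisimple over $\mathfrak l_{Q,C}$, being the sum of the translates of a simple submodule.
So for large $C$ the module $U(\mathfrak g_C)\otimes_{U(\mathfrak q_C)}W$ belongs to $\mathcal O^Q$.
For absolutely irreducible $W$, its unique simple quotient in $\mathcal O^Q$ is denoted by $\underline L(W)$; it contains $W$.

\begin{cor}\label{cor:O}
Suppose that $\sigma$ is absolutely irreducible.
Then $I$ is reducible if and only if, after a finite extension of $C$, we have $\underline L(\sigma')\in\mathcal O^Q$ for some $Q\supsetneq P$.
\end{cor}

This is \cite[Theorem 3.33(ii)]{AH} with its dominance hypothesis removed.

\begin{proof}
We show that the condition on $Q$ is equivalent to $(*_Q)$.
If $\underline L(\sigma')\in\mathcal O^Q$, then $\sigma'$ generates a finite-dimensional $Q$-subrepresentation.
Its dual maps $P$-equivariantly onto $\sigma$, and so has a nonzero map to $I_Q$ by Frobenius reciprocity.

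Conversely, assume $(*_Q)$.
Enlarging $C$, choose an absolutely irreducible finite-dimensional $V\subset I_Q$ such that $\underline L(V')\in\mathcal O^Q$ is defined.
Evaluation at $1$ gives a $P\cap L_Q$-equivariant embedding $\sigma'\subset V'$.
By density of the big cell, $V'$ is spanned by $(\oN\cap L_Q)\sigma'$.
The group $\oN\cap L_Q$ acts on $\underline L(V')$ by exponentials of locally nilpotent elements of $\mathfrak g$, so it preserves every $\mathfrak g_C$-submodule.
Therefore $\sigma'$ generates $\underline L(V')$ over $\mathfrak g_C$, and every $(\mathfrak g_C,P)$-submodule is $Q$-stable.
So $\underline L(V')$ is a simple quotient of $U(\mathfrak g_C)\otimes_{U(\mathfrak p_C)}\sigma'$ in $\mathcal O^P$.
That is, $\underline L(\sigma')\cong\underline L(V')\in\mathcal O^Q$.
\end{proof}

\begin{remark}
The reduction to smooth inducing representations in \cite[Theorem 1.5]{AH} can also be read off.
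There $\sigma=\sigma_0\otimes\tau$, with $\tau$ smooth and $\sigma_0$ simple over $\mathfrak l_C$.
It is assumed that $\underline L(\sigma_0')\in\mathcal O^{Q_0}$, where $Q_0$ is the largest parabolic subgroup whose Lie algebra acts locally finitely on $\underline L(\sigma_0')$.
If $\underline L(\sigma')=\underline L(\sigma_0')\otimes\tau'$ lies in $\mathcal O^Q$, then $Q\subset Q_0$, and $\Hom_{\mathfrak g_C}(\underline L(\sigma_0'),\underline L(\sigma'))$ is a smooth extension of $\tau'$ to $Q$.
The converse is clear, so $(*_Q)$ holds if and only if $Q\subset Q_0$ and $\tau$ extends smoothly to $Q$.
This condition is the same for the three pairs $(G,\sigma)$, $(L_{Q_0},\sigma)$ and $(L_{Q_0},\tau)$, so their principal series are simultaneously reducible.
When they are, the smooth induction of $\tau$ from $Q\cap L_{Q_0}$ contains an irreducible subrepresentation, and this is not dense in the third principal series.
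\end{remark}

\subsection{Split groups}

\begin{thm}\label{thm:split}
Suppose that $G$ is split over $F$ and that $C$ contains a Galois closure of $F$.
Let $\chi\colon Z\to C^\times$ be a continuous character.
Then $(\Ind_B^G\chi)^\cts$ is reducible if and only if $\chi\circ\alpha^\vee$ is non-positive algebraic for some $\alpha\in\Delta$.
\end{thm}

\begin{proof}
Fix $\alpha\in\Delta$, let $L_Q=L_\alpha$, and put $\lambda:=\chi\circ\alpha^\vee$.
By Theorem~\ref{thm:criterion} it suffices to show that $(*_Q)$ holds if and only if $\lambda$ is non-positive algebraic.
The group $L_\alpha$ is generated by $Z$ and the image of the homomorphism $\SL_2(F)\to L_\alpha$ attached to $\alpha$.
Pulling back to $\SL_2(F)$ and using the bottom row $(x,y)$ of a matrix, we identify $I_Q$ with the space of continuous functions on $F^2\setminus\{0\}$ such that $f(tx,ty)=\lambda(t)^{-1}f(x,y)$.

Suppose that $\lambda^{-1}=\prod_\kappa\kappa^{k_\kappa}$ with all $k_\kappa\ge0$.
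Consider the polynomials that are homogeneous of degree $k_\kappa$ in $(\kappa(x),\kappa(y))$ for each embedding $\kappa$.
They form a nonzero finite-dimensional subspace stable under $\SL_2(F)$ and $Z$, so $(*_Q)$ holds.

Conversely, let $V\subset I_Q$ be a nonzero finite-dimensional subrepresentation.
The action of $\mathfrak{sl}_2(F)$ on $V$ integrates to an algebraic representation of the simply connected group $\Res_{F/\Q_p}\SL_2$.
This agrees with the given action on unipotent elements, hence on all of $\SL_2(F)$.
Evaluation at $1$ is a highest weight vector of $V'$ of weight $\lambda^{-1}$.
So $\lambda$ is non-positive algebraic.
\end{proof}

\end{document}
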